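\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\finishproof}{\hfill $\Box$ \vspace{3mm}}
\newcommand{\p}{\partial}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Sp}{{\mathcal S}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Coro}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Riemannian exponential maps on ${\rm Diff}(\T)$\\ as global analytic charts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $k\ge1$, the exponential map of the right-invariant
$H^k$ metric on the group of smooth, orientation preserving circle
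diffeomorphisms is {\em onto} and defines an analytic Fr\'echet chart of an
{\em open dense} set. Any two diffeomorphisms are joined by a smooth minimizing
geodesic. The same holds for real orders $s\ge3/2$, and on closed
$d$-manifolds for $s>d/2+1$. On the circle, smooth minimizers need not exist
if $s<1$.
\end{abstract}

\section{Introduction}

Kappeler, Loubet and Topalov \cite{KLT} proved that the exponential map of the
right-invariant Sobolev metric of integer order $k\ge1$ on ${\rm Diff}(\T)$,
$\T=\R/\Z$, is an analytic chart of a small neighborhood of the identity. In
this paper we determine how far that chart extends. We find that it behaves
like normal coordinates on a complete manifold of finite dimension. This is so
even for $k=1$, where the geodesics are flows of the Camassa--Holm equation
and can leave the group in finite time.

\medskip

We work in a more general setting. Let $(M,g)$ be a closed, connected, real
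analytic Riemannian manifold of dimension $d$, and let $\D$ be the identity
component of its group of $C^\infty$-diffeomorphisms. With
$\Delta=\nabla^*\nabla$ acting on vector fields, put
\[
A=(1+\Delta)^s\quad(s>0)\qquad\text{or}\qquad
A=\sum_{j=0}^s a_j\Delta^j\quad(s\in\Z_{\ge1},\ a_j\ge0,\ a_0a_s>0).
\]
The scalar product $\langle u,v\rangle=\int_M g(Au,v)$, with norm $\|\cdot\|$,
defines a right-invariant weak Riemannian metric $\nu$ on $\D$. The metrics of
\cite{KLT} correspond to $M=\T$, $s=k$, $a_j=1$. A curve $\varphi(t)$ with
$\varphi(0)=\id$, $\dot\varphi(0)=\xi$ and Eulerian velocity
$u=\dot\varphi\circ\varphi^{-1}$ is a geodesic if and only if its momentum is
conserved:
\begin{equation}\label{momentum}
\varphi(t)^*\big(Au(t)\big)=A\xi .
\end{equation}
Here $Au$ is regarded as a one-form density. On $\T$, \eqref{momentum} reads
$(\varphi')^2\,(Au)\circ\varphi=A\xi$. Let $\Omega$ be the set of smooth $\xi$
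whose geodesic exists in $\D$ for $0\le t\le1$, and put $\Exp\xi=\varphi(1)$.
By $\dist(\varphi,\psi)$ we mean the infimum of the lengths of all smooth
paths in $\D$ from $\varphi$ to $\psi$.

\begin{Def}
A vector $\xi\in\Omega$ is minimizing if $\|\xi\|=\dist(\id,\Exp\xi)$. We set
\[
V:=\{\xi\,:\,\lambda\xi\text{ is minimizing for some }\lambda>1\},
\qquad U:=\Exp(V).
\]
\end{Def}

Our positive results hold under the condition
\begin{equation}\label{H}
s>\tfrac d2+1,\qquad\text{or}\qquad d=1\ \text{ and }\ s\in\{1,\tfrac32\}.
\end{equation}
On the circle it is satisfied by every integer $s\ge1$ and every real
$s\ge3/2$.

\begin{Th}\label{Th:onto}
Assume \eqref{H}. Then every $\psi\in\D$ equals $\Exp\xi$ for a minimizing
vector $\xi$. Thus $\Exp:\Omega\to\D$ is onto, and any two elements of $\D$
are joined by a minimizing geodesic in $\D$. If $\psi$ is real analytic, then
so is every $\xi$ with $\Exp\xi=\psi$.
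\end{Th}

\begin{Th}\label{Th:chart}
Assume \eqref{H}. Then $V$ is an open star-shaped neighborhood of $0$ in the
space of smooth vector fields, $U$ is open and dense in $\D$, and
\[
\Exp\big|_V:V\to U
\]
is a Fr\'echet bianalytic diffeomorphism. No strictly larger open subset of
$\Omega$ is mapped by $\Exp$ homeomorphically onto an open set.
\end{Th}

On the circle $U\ne\D$, since $V$ is contractible and $\D$ is not. The local
chart exists for every $s\ge1/2$, but the global statements break down as soon
as the order drops below one.

\begin{Th}\label{Th:fail}
Let $d=1$ and $1/2<s<1$. Then there is a nonempty open subset of $\D$ none of
whose points is joined to $\id$ by a minimizing geodesic in $\D$. In
particular, $U$ is not dense.
\end{Th}

For $s\le1/2$ the distance on ${\rm Diff}(\T)$ vanishes identically
\cite{BBHM}, so that only $\xi=0$ is minimizing.

\medskip

{\it Related work:} The local chart goes back to Constantin and Kolev
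\cite{CK}. After \cite{KLT} it was obtained for real $s\ge1/2$ in the smooth
category by Escher and Kolev \cite{EK}, and on closed manifolds, with analytic
dependence, by Bauer, Harms and Michor \cite{BHM}.

For $s>d/2+1$, Bruveris and Vialard \cite{BV}, improving on Misio\l ek and
Preston \cite{MP}, found minimizing geodesics in the group of
$H^s$-diffeomorphisms. That a geodesic with smooth end points is smooth was
shown by Bruveris \cite{Br} if the end points are not conjugate, and by Heslin
\cite{He} on flat tori, for integer $s$, if the geodesic is already of class
$H^q$ with $q>d/2+2s+5$. Neither hypothesis is known a priori for a minimizer.
Corollary~\ref{Cor:reg} needs neither.

For the $H^1$ metric on ${\rm Diff}(\T)$, the existence of shortest paths was
raised by Khesin and Misio\l ek \cite{KM}. Gallou\"et and Vialard \cite{GV}
showed that smooth geodesics minimize for short times. Di Marino, Natale,
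Tahraoui and Vialard \cite{DNTV} constructed, on an interval, generalized
minimizers among monotone, possibly discontinuous maps. For $s=3/2$, geodesic
completeness is due to Bauer, Kolev and Preston \cite{BKP}.

\medskip

{\it Method:} For $s\ge3/2$ we show that $\Exp$ is a Fredholm map on the
energy space itself, using the decomposition of its differential from
\cite{EMP,MP} and a density argument. We then extend the equivariance method
of \cite{EM,Br} from invertible maps to Fredholm maps. For $s=1$ we minimize
over paths with a free initial labeling. The resulting boundary condition,
together with a Sturm comparison, rules out singularities. For $s<1$ we show
that a minimizer close to a peakon must inherit its cusp.

\medskip

{\it Organization of the paper:} Sections~\ref{Sec:flow} and \ref{Sec:diff}
treat the geodesic flow and the differential of $\Exp$. Existence and
compactness of minimizers are proved in
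Sections~\ref{Sec:strong}--\ref{Sec:crit}. Theorems~\ref{Th:onto} and
\ref{Th:chart} follow in Section~\ref{Sec:chart}, and Theorem~\ref{Th:fail} is
proved in Section~\ref{Sec:fail}. Appendix~\ref{App} contains two lemmas on
equivariant maps.

\medskip

{\it Remaining cases:} We do not decide the range $1<s<3/2$ on the circle, and
we do not treat $s\le d/2+1$ for $d\ge2$. Theorem~\ref{Th:fail} leaves open
whether $\Exp$ is onto for $s<1$.

\medskip

{\it Notation:} Dots and primes denote time and space derivatives. The energy
of a path on $[0,1]$ is the integral of its squared speed. For $q>d/2+1$,
$\D^q$ is the identity component of the Hilbert manifold of
$H^q$-diffeomorphisms, and $R_\varphi f=f\circ\varphi$. Fr\'echet analyticity
is understood as in \cite{BS,KLT}. Constants $C$ may change from line to line.

\section{The geodesic flow}\label{Sec:flow}

Up to the end of Section~\ref{Sec:chart} we assume \eqref{H}. If $s>d/2+1$ we
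put $q=s$. In the two other cases we put $q=4$ and rescale so that $M=\T$ and
$A=(1-\alpha\p_x^2)^s$ with $\alpha>0$.

We use the following result \cite[Lemma 3.1]{BHM}. If $r$ and $r-2p$ lie in
$[1-q,q]$, then $R_\varphi(1+\Delta)^pR_\varphi^{-1}$ is an isomorphism from
the $H^r$ to the $H^{r-2p}$ vector fields along $\varphi$, and it depends
analytically on $\varphi\in\D^q$. The density
$\varphi^*{\rm vol}\in H^{q-1}$ is analytic in $\varphi$ as well. (On $\T$,
for integer $s$, one can use
$R_\varphi\p_xR_\varphi^{-1}=(1/\varphi')\p_x$ instead, as in \cite{KLT}.)

\begin{Lemma}
The metric $\nu$ and its geodesic spray extend analytically to $\D^q$.
\end{Lemma}

{\it Proof.} Let $q=s$. Then $\nu_\varphi(v,v)$ is a linear combination of
terms
$\int|R_\varphi(1+\Delta)^{p}R_\varphi^{-1}v|^2\varphi^*{\rm vol}$ with
$0\le2p\le s$. So $\nu$ is analytic. It is also strong, hence its spray is
analytic. In the other cases
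$B_\varphi=(\varphi')^2R_\varphi AR_\varphi^{-1}$ is an analytic family of
isomorphisms $H^4\to H^{4-2s}$. We have
$\nu_\varphi(v,v)=\int vB_\varphi v/\varphi'$, and \eqref{momentum} is
equivalent to
$\ddot\varphi=-B_\varphi^{-1}(d_\varphi B(\dot\varphi))\dot\varphi$.
\finishproof

Let ${\mathcal O}\subseteq T\D^q$ be the open set of initial data whose
geodesic exists on $[0,1]$, and let $\Omega^q$ be its fiber over $\id$. The map
\[
E:{\mathcal O}\to\D^q\times\D^q,\qquad
(\varphi(0),\dot\varphi(0))\mapsto(\varphi(0),\varphi(1))
\]
is analytic and commutes with right translations. By Lemma~\ref{Lem:A1},
$\Omega=\Omega^q\cap C^\infty$ and $\Exp:\Omega\to\D$ is Fr\'echet analytic.
We also write $\Exp$ for the extension to $\Omega^q$.

An $H^1$-path in $\D^q$ with end points in $\D$ can be approximated in $H^1$
by paths which are piecewise affine in charts and have vertices in $\D$. Hence
$\dist$ is the restriction of the distance of $\D^q$, and it is continuous.
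The main step towards Theorems~\ref{Th:onto} and \ref{Th:chart} is the
following proposition.

\begin{Prop}\label{Prop:main}
\begin{itemize}
\item[(i)] Every $\psi\in\D$ is the image under $\Exp$ of a minimizing vector.
\item[(ii)] If $\xi_n$ are minimizing and $\Exp\xi_n$ converges in $\D$, then
a subsequence of $(\xi_n)$ converges in $C^\infty$ to a minimizing vector.
\end{itemize}
\end{Prop}

\section{The differential of the exponential map}\label{Sec:diff}

The first lemma is the decomposition of \cite{EMP,MP}, with the symbol made
explicit.

\begin{Lemma}\label{Lem:symbol}
Let $\xi\in\Omega$ and $\varphi(t)=\Exp(t\xi)$. Then
$d_\xi\Exp=T\varphi(1)\,(P+R)$. Here $R:H^r\to H^{r+1}$ is bounded for every
$r\ge0$, and $P$ is a classical pseudodifferential operator of order $0$ with
the positive definite principal symbol
\begin{equation}\label{symbol}
\int_0^1\frac{|\zeta|_g^{2s}}{|\zeta|_{\varphi(t)^*g}^{2s}}\,
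\frac{\big(T_x\varphi(t)^\top T_x\varphi(t)\big)^{-1}}{|\det T_x\varphi(t)|}\,dt,
\qquad\zeta\in T_x^*M\setminus\{0\}.
\end{equation}
On $\T$ this symbol equals $\int_0^1(\varphi')^{2s-3}dt$.
\end{Lemma}

{\it Proof.} Vary $\xi$ in a smooth direction $w$, and write the variation of
$\varphi(t)$ as $T\varphi(t)\,y(t)$. The variation of $u$ is then
$\varphi_*\dot y$. Differentiating \eqref{momentum} gives
\[
A_t\dot y+{\mathcal L}_y(A\xi)=Aw,\qquad y(0)=0,\qquad
A_t:=\varphi(t)^*A\,\varphi(t)_* ,
\]
with ${\mathcal L}$ the Lie derivative. The operators $A_t^{-1}$ form a
continuous family of classical pseudodifferential operators of order $-2s$. So
$y\mapsto A_t^{-1}{\mathcal L}_y(A\xi)$ has order $1-2s\le-1$, uniformly in
$t$. Gronwall's inequality yields $\|y(t)\|_{H^r}\le C\|w\|_{H^r}$. Hence
$y(1)=Pw+Rw$ with $P=\int_0^1A_t^{-1}A\,dt$ and $R$ as claimed. Formula
\eqref{symbol} is the transformation rule for principal symbols.
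\finishproof

The symbol involves only first derivatives of $\varphi$. This allows us to
pass to geodesics that are not smooth.

\begin{Prop}\label{Prop:Fred}
For every $\xi\in\Omega^q$, $d_\xi\Exp$ is a Fredholm operator of index zero
on $H^q$.
\end{Prop}

{\it Proof.} Choose $\xi_n\in\Omega$ with $\xi_n\to\xi$ in $H^q$, and a
standard chart around $\Exp\xi$ centered at a smooth diffeomorphism. In this
chart $T_n=d_{\xi_n}\Exp$ converges in norm to $T=d_\xi\Exp$. By
Lemma~\ref{Lem:symbol}, $T_n=b_nP_n$ modulo compact operators, where $b_n$ is
a smooth bundle isomorphism. The symbol of $P_n$ is positive definite, so
$T_n$ is Fredholm of index zero.

The geodesics converge in $C([0,1],\D^q)$, hence in $C([0,1],C^1)$. Therefore
the inverses of the principal symbols of $b_nP_n$ are uniformly bounded. The
norm of a classical operator of order $0$ modulo compact operators is the
supremum of the norm of its principal symbol \cite{Se}. (This holds on $L^2$,
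and on $H^q$ after conjugation with an elliptic operator with scalar principal
symbol.) Thus $T_n$ has an inverse $S_n$ modulo compact operators with
$\sup_n\|S_n\|<\infty$. For large $n$ we have $\|S_n\|\,\|T-T_n\|<1$. Then
$S_nT$ and $TS_n$ are invertible modulo compact operators, so $T$ is Fredholm.
Its index is zero by continuity.
\finishproof

The differential of $E$ at $(\id,\xi)$ is triangular, with diagonal entries
the identity and $d_\xi\Exp$. So Lemma~\ref{Lem:A2} applies to $E$ and gives
the following.

\begin{Coro}\label{Cor:reg}
Let $\xi\in\Omega^q$. If $\Exp\xi$ is smooth, or real analytic, then so is
$\xi$. If moreover $\xi_n\to\xi$ in $H^q$ and $\Exp\xi_n\to\Exp\xi$ in $\D$,
then $\xi_n\to\xi$ in $C^\infty$.
\end{Coro}

\section{Minimizers for $s>d/2+1$}\label{Sec:strong}

We use these results of \cite{BV}. The manifold $\D^s$ is geodesically
complete, and any two of its points are joined by a minimizing geodesic. The
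flow of any $u\in L^2([0,1],H^s)$ is an $H^1$-path in $\D^s$, and its value at
each time depends continuously on $u$.

\medskip

{\it Proof of Proposition~\ref{Prop:main} for $s>d/2+1$.} Statement (i)
follows from \cite{BV} and Corollary~\ref{Cor:reg}.

For (ii), let $\psi=\lim\Exp\xi_n$, and let $\varphi_n$ and $u_n$ be the
geodesics and their Eulerian velocities. Along a subsequence,
$u_n\rightharpoonup u$ in $L^2([0,1],H^s)$. Since $H^s\subset C^1$, the maps
$\varphi_n$ are equicontinuous on $[0,1]\times M$, and we may assume that they
converge uniformly to some $\varphi$. Embed $M$ in a Euclidean space. In
\begin{equation}\label{flow}
\varphi_n(t,x)=x+\int_0^tu_n(\tau,\varphi_n(\tau,x))\,d\tau
\end{equation}
we may replace $\varphi_n$ by $\varphi$ under the integral, with an error
tending to zero. The integral is then a fixed bounded linear functional of
$u_n$. So $\varphi$ is the flow of $u$, and $\varphi(1)=\psi$. Now
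\[
\dist(\id,\psi)^2\le\int_0^1\|u\|^2dt\le\lim\int_0^1\|u_n\|^2dt
=\dist(\id,\psi)^2 .
\]
Thus $\varphi$ is a minimizing geodesic in $\D^s$, and $u_n\to u$ strongly.
Along a further subsequence $u_n(t_0)\to u(t_0)$ for some $t_0$, and then
$(\varphi_n(t_0),\dot\varphi_n(t_0))$ converges in $T\D^s$. Following the
geodesic flow back to $t=0$ gives $\xi_n\to\dot\varphi(0)$ in $H^s$.
Corollary~\ref{Cor:reg} completes the proof.
\finishproof

\section{Minimizers for the Camassa--Holm metric}\label{Sec:CH}

Here $\|u\|^2=\int_\T u^2+\alpha(u')^2$. We use the variable
$\rho=\sqrt{\varphi'}$ of Lenells \cite{Le} and Lee \cite{Lee}. Let
\[
\Sp=\T\times\{\rho\in L^2(\T):\|\rho\|_{L^2}=1\}.
\]
For a point $z=(c,\rho)$ and a tangent vector $\dot z=(\dot c,\dot\rho)$ put
\[
\varphi(x)=c+\int_0^x\rho^2,\qquad v(x)=\dot c+2\int_0^x\rho\dot\rho,\qquad
|\dot z|^2=\int_\T4\alpha\dot\rho^2+\rho^2v^2 .
\]
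We identify $\D$ with the set of $z$ for which $\rho$ is smooth and positive.
There the metric $|\cdot|$ equals $\nu$. It is polynomial in $\rho$, and it is
uniformly equivalent to the product metric because
$|v-\dot c|\le2\|\dot\rho\|_{L^2}$. So $\Sp$ is a complete, strong Riemannian
Hilbert manifold, and its geodesics satisfy
\begin{equation}\label{accel}
|\ddot c|+\|\ddot\rho\|_{L^2}\le C|\dot z|^2 .
\end{equation}

\begin{Lemma}\label{Lem:Q}
For each geodesic $z:[0,1]\to\Sp$ there is a continuous function $Q$ on
$[0,1]\times\T$ such that $\ddot\rho+Q\rho=0$ and
\begin{equation}\label{system}
v'=2\rho\dot\rho,\qquad\dot v'=2\dot\rho^2-2Q\rho^2,\qquad
2\alpha Q'=-4\rho\dot\rho v-\rho^2\dot v .
\end{equation}
The functions $v$, $\dot v$, $Q$ are uniformly bounded in terms of $|\dot z|$.
\end{Lemma}

{\it Proof.} Put $\Pi(t,x)=\int_x^1\rho^2v$. The variation of
$\frac12|\dot z|^2$ is
\[
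\Pi(t,0)\,\delta\dot c+\int_0^14\alpha\dot\rho\,\delta\dot\rho
+\rho v^2\delta\rho+2\Pi\,\p_t(\rho\,\delta\rho)\;dx .
\]
Hence $\dot\Pi(t,0)=0$, and $\ddot\rho+Q\rho=0$ with
$4\alpha Q=\lambda(t)+2\dot\Pi-v^2$, where $\lambda$ is a Lagrange multiplier.
In particular $Q$ is periodic in $x$. Differentiation gives \eqref{system}.
The bounds for $v$, $\dot v$, $\dot\Pi$ and $|\lambda|=\|\lambda\rho\|_{L^2}$
follow in this order from \eqref{accel}.
\finishproof

Let $Y_0(t,x)$ and $Y_1(t,x)$ solve $\ddot Y+QY=0$ with initial data $(1,0)$
and $(0,1)$ respectively. We always use the representative
\begin{equation}\label{rep}
\rho(t)=Y_0(t)\rho(0)+Y_1(t)\dot\rho(0).
\end{equation}
Left translation by $\psi\in\D$ extends to the smooth map
$\psi\cdot z=(\psi(c),\sqrt{\psi'\circ\varphi}\,\rho)$ of $\Sp$. An $H^1$-path
$z$ in $\Sp$ is a {\em $\psi$-path} if $z(1)=\psi\cdot z(0)$. It is
{\em optimal} if, in addition, $\rho\ge0$ and its energy equals
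$\dist(\id,\psi)^2$.

\begin{Lemma}\label{Lem:relax}
Every $\psi$-path has energy at least $\dist(\id,\psi)^2$, and an optimal
$\psi$-path exists.
\end{Lemma}

{\it Proof.} Replacing $\rho$ by $|\rho|$ gives a $\psi$-path of the same
energy, so let $\rho\ge0$. Apply the heat operator $e^{\epsilon\p_x^2}$ to
$\rho(t)$ and normalize in $L^2$. This gives paths $z_\epsilon$ in $\D$ which
converge to $z$ in $H^1([0,1],\Sp)$. Both $z_\epsilon(1)$ and
$\psi\cdot z_\epsilon(0)$ tend to $z(1)$. They can be joined within $\D$,
using a great circle arc for $\rho$, by a path of length $o(1)$. By right
invariance $\dist(z_\epsilon(0),\psi\cdot z_\epsilon(0))=\dist(\id,\psi)$.
The first claim follows.

Now take smooth paths $\varphi_n$ in $\D$ from $\id$ to $\psi$ whose energies
tend to $\dist(\id,\psi)^2$. We relabel them so as to spread the energy
evenly, in the spirit of \cite{BC}. Right translation by $\eta\in\D$ produces
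a $\psi$-path of the same energy, and it replaces the smooth positive function
$e_n=\int_0^1(\rho_n^2+\dot\rho_n^2)\,dt$ by $(e_n\circ\eta)\eta'$. Choose
$\eta$ so that this function is constant in $x$. The constants are bounded in
$n$. Hence $\rho_n$ is uniformly bounded, and $r_n=\rho_n^2=\varphi_n'$ is
bounded in $H^1([0,1],L^2)$. Along a subsequence, $\varphi_n\to\varphi$
uniformly, $r_n\rightharpoonup r=\varphi'$ in $H^1([0,1],L^2)$, and
$\dot c_n\rightharpoonup\dot c$ in $L^2$.

By convexity, $\iint\dot r^2/(r+\delta)\le\liminf4\iint\dot\rho_n^2$ for each
$\delta>0$. Letting $\delta\to0$, we see that $\rho=\sqrt r$ lies in
$H^1([0,1],L^2)$ and that $\iint\dot\rho^2\le\liminf\iint\dot\rho_n^2$. Next,
for smooth $\chi(t,x)$ the functions $B_n=\int_x^1\varphi_n'\chi$ converge
uniformly, as an integration by parts shows. So
\[
\iint r_nv_n\chi=\int\dot c_nB_n(t,0)\,dt+\iint\dot r_nB_n
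\longrightarrow\iint rv\chi .
\]
It follows that $\liminf\iint r_nv_n^2\ge\iint r(2v\chi-\chi^2)$. Letting
$\chi\to v$ in $L^2$, we conclude that $z=(c,\rho)$ has energy at most
$\dist(\id,\psi)^2$. It is a $\psi$-path because
$\varphi(1)=\psi\circ\varphi(0)$ and $\rho\ge0$.
\finishproof

By Lemma~\ref{Lem:relax}, an optimal $\psi$-path is a geodesic of $\Sp$.
Varying its initial point gives the boundary condition
\begin{equation}\label{BC}
\big\langle\dot z(1),\,d_{z(0)}(\psi\,\cdot)\,\zeta\big\rangle_\Sp
=\big\langle\dot z(0),\zeta\big\rangle_\Sp
\qquad\text{for all }\zeta\in T_{z(0)}\Sp .
\end{equation}

\begin{Lemma}\label{Lem:start}
There is an optimal $\psi$-path with $z(0)=\id$.
\end{Lemma}

{\it Proof.} Let $z$ be optimal, and put $\eta=\varphi(0)$ and
$Z=\{x:\rho(0,x)=0\}$. Then $\rho(1)=0$ on $Z$ too. Apply \eqref{BC} to
$\zeta=(0,f)$ with $f=0$ outside $Z$. This gives
$\sqrt{\psi'\circ\eta}\,\dot\rho(1)=\dot\rho(0)$ almost everywhere on $Z$.
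But there $\dot\rho(0)\ge0\ge\dot\rho(1)$, since $\rho\ge0$. So
$\dot\rho(0)=0$ on $Z$, and \eqref{rep} shows that $\rho(t)=0$ on $Z$ for all
$t$.

The map $\eta$ is monotone and absolutely continuous, so
$Tf=(f\circ\eta)\rho(0)$ is an isometric embedding of $L^2(\T)$ into itself.
Its range contains $1_I\rho(0)=T1_{\eta(I)}$ for every arc $I$. Hence the
range consists of all functions that vanish on $Z$. Put
$\tilde\rho(t)=T^{-1}\rho(t)\ge0$ and $\tilde c(t)=\varphi(t,x_0)$, where
$\eta(x_0)=0$. Then $\tilde\varphi(t)\circ\eta=\varphi(t)$, so $\tilde z$
joins $\id$ to $\psi$. It has the same energy as $z$, because
$T\p_t\tilde\rho=\dot\rho$ and $T(\tilde\rho\tilde v)=\rho v$.
\finishproof

\begin{Lemma}\label{Lem:apriori}
An optimal $\psi$-path with $z(0)=\id$ is a geodesic in $\D$. If $\psi$ ranges
over a compact subset of $\D$, the initial velocities of all such paths form a
bounded subset of $C^\infty(\T)$.
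\end{Lemma}

{\it Proof.} All bounds below are uniform for $\psi$ in a compact set. Put
\[
\beta=\sqrt{\psi'},\qquad b=\dot\rho(0),\qquad
h=\tfrac12\big(v'(1)-v'(0)\big)=\beta\dot\rho(1)-b .
\]
For a smooth vector field $\zeta$, condition \eqref{BC} says that
\[
\int(\psi')^2v(1)\zeta+\alpha\,v'(1)\frac{(\psi'\zeta)'}{\psi'}
=\int v(0)\zeta+\alpha\,v'(0)\zeta' .
\]
Equivalently,
\begin{equation}\label{h}
2\alpha h'=(\psi')^2v(1)-v(0)+\alpha\,v'(1)\,\psi''/\psi' .
\end{equation}
As $h$ has mean zero, it is bounded in $H^1$.

By \eqref{rep} we have two equations for $b$, namely
$Y_1(1)b=\beta-Y_0(1)$ and $(1-\beta\dot Y_1(1))b=\beta\dot Y_0(1)-h$. For any
constant $L$ they combine to
\begin{equation}\label{b}
\Big(1+\beta\big(LY_1(1)-\dot Y_1(1)\big)\Big)\,b
=\beta\dot Y_0(1)-h+L\beta\big(\beta-Y_0(1)\big).
\end{equation}
We claim that $\dot Y_1(1)\le LY_1(1)$ for some $L$ that depends only on
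$\sup|Q|$. For almost every $x$, $\rho(\cdot,x)$ is a nonnegative solution of
$\ddot Y+QY=0$ which is positive at $t=0$ and $t=1$. An interior zero would be
double, so it is positive throughout. Hence
$Y_1=\rho\int_0^t\rho^{-2}\ge0$, and by continuity $Y_1\ge0$ for all $x$. Write
$Y_1(1-\delta)=a_0Y_1(1)-a_1\dot Y_1(1)$ by means of the fundamental solutions
at $t=1$. If $\delta$ is small in terms of $\sup|Q|$, then $0<a_0\le2$ and
$a_1\ge\delta/2$. The claim follows with $L=4/\delta$.

The coefficient of $b$ in \eqref{b} is therefore at least $1$, and $b$ is
bounded in $C^0$. Suppose that $b$ is bounded in $C^j$, and that
$v,\dot v,Q$ are bounded in $C([0,1],C^j)$. By \eqref{rep}, so are $\rho$ and
$\dot\rho$. By \eqref{system}, $v,\dot v,Q$ are then bounded in
$C([0,1],C^{j+1})$, and hence so are $Y_i$ and $\dot Y_i$. By \eqref{h}, $h$
is bounded in $C^{j+1}$, and by \eqref{b}, so is $b$. By induction $\rho$ is
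smooth, and $v(0)$ is bounded in $C^\infty$.

The argument about double zeros now applies to every $x$, so $\rho>0$. Thus
$z$ is a path of least energy in $\D$, hence a geodesic.
\finishproof

{\it Proof of Proposition~\ref{Prop:main} for $s=1$.} Statement (i) follows
from Lemmas~\ref{Lem:start} and \ref{Lem:apriori}. In (ii),
Lemma~\ref{Lem:apriori} gives a subsequence with $\xi_n\to\xi$ in $C^\infty$.
The geodesics converge in $\Sp$ to an optimal $\psi$-path, where
$\psi=\lim\Exp\xi_n$. By the same lemma this path lies in $\D$. So $\xi$
belongs to $\Omega$ and is minimizing.
\finishproof

\section{Minimizers for the critical order $s=3/2$}\label{Sec:crit}

We use the variable $\sigma=\log\varphi'\in H^{1/2}$, which describes the
Weil--Petersson class \cite{Sh}. Write $f_I$ for the mean of $f$ over an
interval $I$ with $|I|\le1$. The Trudinger inequality for $H^{1/2}$ and
scaling give, for all $p,B>0$,
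\begin{equation}\label{Tr}
\big(e^{p|f-f_I|}\big)_I\le C(p,B)\qquad\text{if }\|f\|_{H^{1/2}}\le B .
\end{equation}
In particular $H^{1/2}\subset BMO$, and $f\mapsto e^f$ is smooth from
$H^{1/2}$ to each $L^p$, $p<\infty$.

Let $\W=\T\times(H^{1/2}/\R)$. We write its points as $z=(c,\sigma)$ with
$\int e^\sigma=1$, and put $\varphi=\id+c+\p_x^{-1}(e^\sigma-1)$, where
$\p_x^{-1}$ is the primitive of mean zero. Then $\D$ is dense in $\W$. By
\eqref{Tr} and Jensen's inequality, $|\varphi(I)|$ is comparable to
$|I|e^{\sigma_I}$, so each $\varphi$ is quasisymmetric. Composition with a
quasisymmetric homeomorphism is an automorphism of $H^{1/2}/\R$, and its norm
and that of its inverse are bounded in terms of the quasisymmetry constant
\cite{NS}. For $u=\dot\varphi\circ\varphi^{-1}$ we have
$\dot\sigma=u'\circ\varphi$. Hence $\dot z\mapsto u$ is an isomorphism
$T_z\W\to H^{3/2}$.

\begin{Lemma}\label{Lem:W}
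The formula $|\dot z|=\|u\|$ defines a smooth, strong and complete Riemannian
metric on $\W$. On each metric ball it is uniformly equivalent to the flat
metric, and the quasisymmetry constants are bounded.
\end{Lemma}

{\it Proof.} The multiplier $(1+\alpha\zeta^2)^{3/2}/\zeta^2$ equals
$\alpha^{3/2}|\zeta|$ up to a symbol of order $-1$. Therefore
\[
\|u\|^2=\Big(\int u\Big)^2+\iint_{\T^2}k(y-x)\,|u'(x)-u'(y)|^2dx\,dy ,
\]
where $k$ is even and smooth off $\Z$, and the $j$-th derivative of
$k(y)-k_0y^{-2}$ is $O(y^{-1-j})$ as $y\downarrow0$, for a constant $k_0$. So
for $r\le-\delta<0$ the function $\kappa(r)=e^{2r}k(e^r)$ is bounded, and all
its derivatives are $O(e^r)$.

The term $\int u=\int\dot\varphi\,e^\sigma$ is smooth. With
$\ell=\int_x^ye^\sigma$, the double integral equals
\[
2\!\!\iint\limits_{\substack{0\le x\le1\\0<y-x\le1/2}}\!\!
w_\sigma\,\frac{|\dot\sigma(x)-\dot\sigma(y)|^2}{(y-x)^2},\qquad
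w_\sigma=\kappa(\log\ell)\,e^{\sigma(x)+\sigma(y)}\Big(\frac{y-x}{\ell}\Big)^2 .
\]
Split the domain into the sets where $x$ lies in a dyadic interval $I_0$ and
$|I_0|/2<y-x\le|I_0|$. Let $I$ be the union of $I_0$ and its right neighbor.
Let $\sigma$ vary in a small ball of $H^{1/2}$ around a normalized function,
so that $\ell$ stays below $1$ by a fixed amount. Write $D^j$ for the $j$-th
derivative in $\sigma$ along a unit vector $f\in H^{1/2}$.

The product of the last two factors of $w_\sigma$ depends only on
$\sigma-\sigma_I$. By \eqref{Tr} and Jensen's inequality, this product and its
derivatives have bounded mean square on each of the sets above. The
derivatives of $\log\ell$ are $O(1+|f_I|)=O(1+|\log|I||)$. They occur only
together with a derivative of $\kappa$, which is $O(\ell)=O(|I|^{1/2})$. Thus
$D^jw_\sigma$ has mean square at most $C_j$ on each set. The Cauchy--Schwarz
inequality and the embedding $H^{1/4}\subset L^4$, rescaled to $I$, now give
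\begin{align*}
\iint|D^jw_\sigma|\frac{|\dot\sigma(x)-\dot\sigma(y)|^2}{(y-x)^2}
&\le C\sum_I\big(|\dot\sigma-\dot\sigma_I|^4\big)_I^{1/2}\\
&\le C\sum_I|I|^{-1/2}\iint_{I\times I}
\frac{|\dot\sigma(x)-\dot\sigma(y)|^2}{|x-y|^{3/2}}
\le C\|\dot\sigma\|_{H^{1/2}}^2 .
\end{align*}
The last step uses $\sum_{I\ni x,y}|I|^{-1/2}\le C|x-y|^{-1/2}$. By Taylor's
formula the metric is smooth. It is strong because $\dot z\mapsto u$ is an
isomorphism.

For the rest we argue as in \cite{Re}. Let $I,J$ be adjacent arcs of equal
length, and put $\theta=\log(|\varphi(I)|/|\varphi(J)|)$ along a path from
$\id$. Then
\[
|\dot\theta|=|(u')_{\varphi(I)}-(u')_{\varphi(J)}|
\le C\|u'\|_{BMO}(1+|\theta|)\le C|\dot z|(1+|\theta|).
\]
So the quasisymmetry constant is bounded in terms of the length of the path.
This gives the uniform equivalence on balls, and completeness follows.
\finishproof

As in Section~\ref{Sec:flow}, the distance of $\W$ restricts to $\dist$ on
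$\D$. Let $\Exp_\W:H^{3/2}\to\W$ be the exponential map of $\W$ at $\id$.

\begin{Lemma}\label{Lem:critreg}
The map $\Exp_\W$ extends $\Exp$. The statements of Corollary~\ref{Cor:reg} on
smoothness and convergence hold for $\Exp_\W$, with $H^{3/2}$ in place of
$H^q$.
\end{Lemma}

{\it Proof.} Conjugation by a rotation is an isometry which fixes $\id$, and
it acts by $(c,\sigma)\mapsto(c,\sigma(\cdot+h))$. So $\Exp_\W$ commutes with
translations. If $\xi$ is smooth, then $(t,h)\mapsto\Exp_\W(t\xi(\cdot+h))$ is
smooth. Hence $\Exp_\W(t\xi)$ is a smooth curve in $\D$, and it is a geodesic
there.

For such $\xi$ the symbol in Lemma~\ref{Lem:symbol} equals $1$. Since
$\delta\sigma=\delta\varphi'/\varphi'$, the operator $d_\xi\Exp_\W$ differs
from $w\mapsto(0,w')$ by a compact operator on $H^{3/2}$. By density and norm
continuity this holds for all $\xi\in H^{3/2}$. So $d_\xi\Exp_\W$ is always
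Fredholm, and Lemma~\ref{Lem:A2} applies to the map
$\xi\mapsto(e^{2\pi ic},\sigma)\in H^{1/2}(\T,\R^3)$.
\finishproof

{\it Proof of Proposition~\ref{Prop:main} for $s=3/2$.} Let $\psi_n\to\psi$ in
$\D$, and let $z_n$ be smooth paths in $\D$ from $\id$ to $\psi_n$ whose
energies tend to $\dist(\id,\psi)^2$. By Lemma~\ref{Lem:W} we may assume that
$z_n\rightharpoonup z$ weakly in $H^1$ for the flat metric, and that
$u_n\rightharpoonup u$ in $L^2([0,1],H^{3/2})$. The compact embedding
$H^{1/2}\subset L^2$ and \eqref{Tr} give $\varphi_n\to\varphi$ in
$C([0,1],H^1)$. As $H^{3/2}\subset C^{1/2}$, we can pass to the limit in
\eqref{flow}, so $u$ is the Eulerian velocity of $z$. As in
Section~\ref{Sec:strong}, $z$ is a minimizing geodesic of $\W$, and
$u_n\to u$ strongly. With $\psi_n=\psi$, Lemma~\ref{Lem:critreg} gives (i).

For (ii), let $z_n$ be the geodesics $\Exp(t\xi_n)$. The operators
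$R_{\varphi_n(t)}$ on $H^{1/2}/\R$ are uniformly bounded. They converge to
$R_{\varphi(t)}$ on smooth functions, hence strongly. So
$\dot\sigma_n=u_n'\circ\varphi_n$ and $\dot c_n=\int u_n\circ\varphi_n$
converge strongly in $L^2$ with respect to $t$. Along a subsequence,
$(z_n(t_0),\dot z_n(t_0))$ therefore converges in $T\W$ for some $t_0$. Hence
$\xi_n\to\dot z(0)$ in $H^{3/2}$, and by Lemma~\ref{Lem:critreg} in
$C^\infty$.
\finishproof

\section{A dense Fr\'echet analytic chart of $\D$}\label{Sec:chart}

{\it Proof of Theorem~\ref{Th:onto}.} Combine
Proposition~\ref{Prop:main}\,(i), right invariance and
Corollary~\ref{Cor:reg}.
\finishproof

{\it Proof of Theorem~\ref{Th:chart}.} Let $V'$ be the set of $\xi\in\Omega$
such that $\xi$ is the only minimizing vector with image $\Exp\xi$, and
$d_\xi\Exp$ is injective on $H^q$.

We first show that $V\subseteq V'$, by the classical arguments. They use only
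the first and second variation formulas, which hold on $\D^q$ because the
metric and its spray are smooth. Let $\varphi(t)=\Exp(t\xi)$ be minimizing on
$[0,\lambda]$, $\lambda>1$. Any minimizing geodesic from $\id$ to
$\varphi(1)$, followed by $\varphi|_{[1,\lambda]}$, is minimizing. So it has
no corner, and it coincides with $\varphi$. Next, a nonzero vector in the
kernel of $d_\xi\Exp$ gives a Jacobi field $J$ with $J(0)=J(1)=0$ and
$a:=\nabla_tJ(1)\ne0$. Extend $J$ by zero to $[0,\lambda]$, and choose a smooth
field $Z$ along $\varphi$ with $Z(0)=Z(\lambda)=0$ and $Z(1)=-a$. The index
form of $J+\epsilon Z$ is $-2\epsilon\,\nu(a,a)+O(\epsilon^2)$, which
contradicts minimality.

Now let $\xi\in V'$ and $\psi=\Exp\xi$. By Proposition~\ref{Prop:Fred},
$d_\xi\Exp$ is invertible. So $E$ maps a neighborhood ${\mathcal O}_1$ of
$(\id,\xi)$ in $T\D^q$ bianalytically onto a neighborhood of $(\id,\psi)$.
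Lemma~\ref{Lem:A1} applies to the local inverse. Hence the map $L$ defined by
$(\id,L(\eta))=E^{-1}(\id,\eta)$ is Fr\'echet analytic near $\psi$ in $\D$.

By Proposition~\ref{Prop:main}\,(ii), if $\eta\in\D$ is close to $\psi$, then
every minimizing vector with image $\eta$ lies in ${\mathcal O}_1$, and so
equals $L(\eta)$. By (i) there is such a vector. Thus $L(\eta)\in V'$. As
$L(\Exp\xi')=\xi'$ for $\xi'$ near $\xi$, the sets $V'$ and $\Exp(V')$ are
open, and $\Exp$ is a bianalytic bijection between them. Since $V'$ is open
and consists of minimizing vectors, $V'\subseteq V$. So $V=V'$.

If $\xi$ is minimizing, then $t\xi\in V$ for $0\le t<1$. Hence $V$ is
star-shaped, and $U$ is dense by Theorem~\ref{Th:onto}.

Finally, suppose that $\Exp$ maps an open set $\tilde V\supseteq V$
homeomorphically onto an open set. As $U$ is dense, $V$ is dense in
$\tilde V$. So all elements of $\tilde V$ are minimizing. As $\tilde V$ is
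open, $\tilde V\subseteq V$.
\finishproof

\section{Metrics of order less than one}\label{Sec:fail}

Let $M=\T$, $A=(1-\alpha\p_x^2)^s$, $1/2<s<1$ and $\gamma=2s-1\in(0,1)$. Let
$K$ be the Green's function of $A$, so that
$\langle K(\cdot-y),f\rangle=f(y)$. It is a periodized Bessel kernel. It is
even, and for $0<|y|\le1/2$ and $j=1,2$,
\begin{equation}\label{K}
C^{-1}|y|^\gamma\le k(y):=K(0)-K(y)\le C|y|^\gamma,\qquad
|K^{(j)}(y)|\le C|y|^{\gamma-j}.
\end{equation}
For an interval $J$ with $|J|\le1$, put
$[f]_J^2=\iint_{J\times J}|f(y)-f(z)|^2|y-z|^{-1-2s}$. By \eqref{K},
$[K]_{[-\ell,\ell]}\le C\ell^{\gamma/2}$. The standard embedding and extension
theorems on the unit interval give, after scaling,
\begin{equation}\label{scal}
\mathop{\rm osc}_Jf\le C|J|^{\gamma/2}[f]_J,\qquad
[f]_J\le C|J|^{1-s}\|f'\|_{L^2(J)},\qquad\|1_Jf\|\le C[f]_J .
\end{equation}
In the last inequality, $f$ must vanish at both ends of $J$.

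\begin{Lemma}\label{Lem:Lip}
Let $w(t,x)$ be bounded, measurable and uniformly Lipschitz in $x$, and
suppose that its time-one flow $\psi$ lies in $\D$. Then
$\dist(\id,\psi)^2\le\int_0^1\|w\|^2dt$.
\end{Lemma}

{\it Proof.} Mollifying $w$ does not increase its energy. It gives time-one
flows $\psi_\epsilon\in\D$ which are uniformly bi-Lipschitz and tend uniformly
to $\psi$. The Eulerian velocity of the straight path from $\psi_\epsilon$ to
$\psi$ is bounded in $H^1$ and tends to $0$ in $L^2$. So it tends to $0$ in
$H^s$.
\finishproof

Put $r_l=2^{-l}$ and $Z_0=\{f\in H^s:f(0)=0\}$. For $l\ge1$, let $Z_l$ consist
of those $f\in Z_0$ which are supported in $[-r_l,r_l]$. Every $u\in H^s$ has
the orthogonal decomposition $u=pK+u^\perp$, with $p=u(0)/K(0)$ and
$u^\perp\in Z_0$. Let $N_l$ be the norm of the orthogonal projection of $u$
onto $Z_l$. Thus $N_l\le N_0=\|u^\perp\|$.

\begin{Lemma}\label{Lem:local}
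If $r_j/4\le\ell\le1/2$, then
$[u^\perp]_{[-\ell,\ell]}\le C\ell^{\gamma/2}\sum_{l=0}^jr_l^{-\gamma/2}N_l$.
\end{Lemma}

{\it Proof.} This is clear for $\ell>1/8$. Otherwise choose $1\le i\le j$ with
$r_i/8<\ell\le r_i/4$, and put $I=[-\ell,\ell]$. By the Hahn--Banach theorem
there is $F\in H^s$ with $\langle F,u^\perp\rangle=[u^\perp]_I$ and
$|\langle F,f\rangle|\le[f]_I$ for all $f$. Then $\|F\|\le C$. Since
$F(z)=\langle F,K(\cdot-z)\rangle$, we get from \eqref{K} and \eqref{scal} that
\[
|F(0)|\le C\ell^{\gamma/2},\qquad
|F(z)|+|zF'(z)|\le C\ell^{1-\gamma/2}|z|^{\gamma-1}\le C\ell^{\gamma/2}
\quad(2\ell\le|z|\le\tfrac12).
\]
Hence $\|F^\perp\|\le C$, and
$|F^\perp(z)|+|z(F^\perp)'(z)|\le C\ell^{\gamma/2}$ for the same $z$. Also
$[u^\perp]_I=\langle F^\perp,u\rangle$.

Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Put
$\chi_0=1$ and $\chi_l=\chi(\cdot/r_l)$ for $l\ge1$. In the decomposition
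\[
F^\perp=\sum_{l<i}(\chi_l-\chi_{l+1})F^\perp+\chi_iF^\perp ,
\]
the term with index $l\le i$ lies in $Z_l$. By \eqref{scal} its norm is at
most $C(\ell/r_l)^{\gamma/2}$. Pairing with $u$ gives the claim.
\finishproof

{\it Proof of Theorem~\ref{Th:fail}.} Put $\theta(\ell)=\int_0^\ell dy/k(y)$,
which is comparable to $\ell^{1-\gamma}$. Fix $0<c\le1/4$ so small that
$p_0=c/K(0)$ satisfies $2p_0<\theta(1/2)-\theta(1/4)$. The set
\[
O_\epsilon=\{\psi\in\D:\ |\psi(0)-c|<\epsilon,\ \
\dist(\id,\psi)^2<c^2/K(0)+\epsilon\}
\]
is open. It contains the time-one flow of $cK_1(x-ct)/K_1(0)$ if $K_1$ is
smooth and close to $K$ in $H^s$. Suppose that a minimizing geodesic $\varphi$
in $\D$ joins $\id$ to some $\psi\in O_\epsilon$. We derive a contradiction
for small $\epsilon$.

Let $x(t)=\varphi(t,0)$, and let $u(t,y)$ be the Eulerian velocity at the
point $x(t)+y$. In this frame particles move by $\dot y=u(t,y)-u(t,0)$. Define
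$p(t)$ and $N_l(t)$ from $u(t)$ as above. Then $p=\dot x/K(0)$ and
$\|u\|^2=\dot x^2/K(0)+N_0^2$. For small $\epsilon$ the energy bound forces
$|\int_0^1\dot x\,dt-c|<\epsilon$, and therefore
\begin{equation}\label{small}
\int_0^1\big((p-p_0)^2+N_0^2\big)\,dt\le C\epsilon .
\end{equation}
Put $e_j=|p-p_0|+\sum_{l\le j}r_l^{-\gamma/2}N_l$. By Lemma~\ref{Lem:local}
and \eqref{scal},
\begin{equation}\label{cusp}
|u(t,0)-u(t,y)-p_0k(y)|\le C_0\,e_j(t)\,k(y)\qquad
(r_j/4\le|y|\le1/2).
\end{equation}
Fix $\delta=\min(1,p_0/(2C_0))$. Let ${\mathcal M}f(t)$ be the supremum of the
root mean squares of $f$ over the closed intervals containing $t$. The
operator ${\mathcal M}$ is sublinear, and $\{{\mathcal M}f>\lambda\}$ is open
and has measure at most $C\lambda^{-2}\int f^2$.

\medskip

{\it Claim.} Let $j\ge1$, $r=r_{j+1}$ and $\tau=r^{1-\gamma}$. Let
$I=[t_1,t_2]\subseteq[0,1]$ have length greater than $2\tau$, and suppose that
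${\mathcal M}(1_Ie_j)\le\delta$ at $t_1$ and at $t_2$. Then, with $C$
independent of $j$, $I$ and $\epsilon$,
\begin{equation}\label{claim}
\int_{t_1+\tau}^{t_2-\tau}N_{j+1}^2\,dt\le Cr .
\end{equation}

To prove this, let $-\ell(t)$ be the position of the particle which is at $-r$
at time $t_1$. By \eqref{cusp},
$|\frac d{dt}\theta(\ell)-p_0|\le C_0e_j$ as long as $r/2\le\ell\le1/2$. So
$\theta(\ell(t))-\theta(r)$ lies between $\frac12p_0(t-t_1)$ and
$\frac32p_0(t-t_1)$. It follows that $r\le\ell<1/2$ on all of $I$, and that
$\ell\le Cr$ on $[t_1,t_1+\tau]$.

We modify the flow inside $J(t)=[-\ell(t),0]$ only. For
$t_1+\tau\le t\le t_2$ we replace $u$ by $u-f$, where
$f\in C_c^\infty((t_1+\tau,t_2)\times(-r,0))$ is arbitrary. For
$t_1\le t\le t_1+\tau$ we move the particle which starts at $y\in[-r,0]$ along
$\ell(t)\eta_t(y/r)$, where $\eta_t$ is a path of increasing diffeomorphisms
of $[-1,0]$ with $\eta_{t_1}=\id$. There is a unique choice of
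$\eta_{t_1+\tau}$ for which the modified flow equals $\varphi$ at time $t_2$.
We join $\id$ to it by letting $\sqrt{\eta_t'}$ run at constant speed along a
great circle of the unit sphere of $L^2(-1,0)$. (This is the finite diameter
phenomenon of \cite{Le,BM}.) Then $\omega=\dot\eta\circ\eta^{-1}$ satisfies
$\|\omega'\|_{L^2}\le\pi/\tau$, whatever $f$ is.

During $[t_1,t_1+\tau]$ the new velocity is $u+h$, with
\[
h=1_{J}\big(\bar u-u+\ell\,\omega(\cdot/\ell)\big).
\]
Here $\bar u$ is the affine function which agrees with $u$ at the ends of $J$.
By \eqref{scal} and Lemma~\ref{Lem:local},
\[
\|h\|\le C[u]_J+C\ell^{1-\gamma/2}/\tau\le Cr^{\gamma/2}(1+e_j).
\]
Moreover $h\in Z_l$ for some $l\le j$ with $r_l\le2\ell$. So
$|\langle u,h\rangle|\le N_l\|h\|\le Cr^{\gamma/2}e_j\|h\|$. On this time
interval the energy therefore increases by at most
\[
Cr^\gamma\int_{t_1}^{t_1+\tau}(1+e_j^2)\,dt\le Cr^\gamma\tau=Cr .
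\]
The modified field is Lipschitz in $x$, and its time-one flow is $\psi$. By
Lemma~\ref{Lem:Lip} and minimality,
$\int_{t_1+\tau}^{t_2}(2\langle u,f\rangle-\|f\|^2)\,dt\le Cr$.

Let $P_-$ and $P_+$ be the orthogonal projections onto the functions supported
in $[-r,0]$ and in $[0,r]$. Taking the supremum over $f$ gives
$\int_{t_1+\tau}^{t_2}\|P_-u\|^2\le Cr$. Reversing $t$ and $y$ gives
$\int_{t_1}^{t_2-\tau}\|P_+u\|^2\le Cr$. By the last inequality in
\eqref{scal}, $N_{j+1}\le C(\|P_-u\|+\|P_+u\|)$. This proves the claim.

\medskip

Fix a large $j_0$. By \eqref{small}, if $\epsilon$ is small in terms of $j_0$,
the closed set
$G_{j_0}=\{t\in[0,1]:{\mathcal M}(1_{[0,1]}e_{j_0})\le\delta/2\}$ has measure
at least $3/4$. We construct decreasing closed sets $G_j$, of measure at least
$1/2$ and with convex hulls $I_j$, such that
\[
{\mathcal M}(1_{I_j}e_j)\le\frac\delta2+\sum_{j_0<l\le j}r_l^{(1-\gamma)/4}
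\le\delta\qquad\text{on }G_j .
\]
Given $G_j$, apply the claim to $I_j=[t_1,t_2]$. Put
$I'=[t_1+\tau,t_2-\tau]$ and
\[
G_{j+1}=G_j\cap I'\cap
\big\{{\mathcal M}(1_{I'}r^{-\gamma/2}N_{j+1})\le r^{(1-\gamma)/4}\big\}.
\]
By \eqref{claim}, $G_j\setminus G_{j+1}$ has measure at most
$2r^{1-\gamma}+Cr^{(1-\gamma)/2}$. Since $\gamma<1$, both series converge, and
the induction goes through if $j_0$ is large.

For almost every $t$ in $\bigcap_jG_j$ we have $e_j(t)\le\delta$ for all $j$.
For such $t$, \eqref{cusp} gives
$u(t,0)-u(t,y)\ge\frac12p_0k(y)\ge C^{-1}|y|^\gamma$ for all $|y|\le1/2$. This
is impossible, since $u(t)$ is smooth.
\finishproof

\appendix

\section{Equivariant maps}\label{App}

By the Morrey--Grauert theorem, real analytic manifolds embed analytically in
Euclidean spaces. Choose real analytic vector fields $X_1,\dots,X_m$ which
span $TM$ at each point; on $\T$ take only $X_1=\p_x$. For $h\in\R^m$ let
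$\tau_h$ be the time-one flow of $\sum h_iX_i$. The map
$(f,h)\mapsto f\circ\tau_h$ is continuous on $H^q\times\R^m$ for $q\ge0$. If
$h\mapsto f\circ\tau_h$ is smooth into $H^q$ near $0$, then
\[
X_i^jf=\p_{h_i}^j\big|_{h=0}(f\circ\tau_h)\in H^q
\]
for all $i$ and $j$. By ellipticity $f$ is then smooth, and the seminorms
$\|X_i^jf\|_{H^q}$ define the $C^\infty$-topology.

The first lemma is an analytic form of a principle of Ebin and Marsden
\cite{EM}; compare \cite{Br} and \cite[Appendix B]{BHM}.

\begin{Lemma}\label{Lem:A1}
Let $N$, $N'$ be real analytic manifolds, $q>d/2$, and $O\subseteq H^q(M,N)$
open. Let $\Phi:O\to H^q(M,N')$ be analytic, with
$\Phi(f\circ\tau_h)=\Phi(f)\circ\tau_h$ for $(f,h)$ near $O\times\{0\}$. Then
$\Phi$ restricts to a Fr\'echet analytic map
$O\cap C^\infty\to C^\infty(M,N')$.
\end{Lemma}

{\it Proof.} Left composition with analytic embeddings and retractions is
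analytic and commutes with $\tau_h$. So we may assume that $N$ and $N'$ are
Euclidean spaces. Near a smooth $f_0\in O$, $\Phi$ extends holomorphically to
a ball of the complexified space $H^q$. By the identity theorem the extension
is equivariant for small $h$ on a smaller ball $B$. For smooth $f\in B$ we get
$X_i^j\Phi(f)=\p_{h_i}^j|_{h=0}\Phi(f\circ\tau_h)$. By the chain rule this is a
continuous $H^q$-valued function of $f\in B\cap C^\infty$. Hence
$\Phi:B\cap C^\infty\to C^\infty$ is continuous. Cauchy's formula on complex
lines holds in $H^q$, and therefore in $C^\infty$. A continuous map which is
analytic on complex lines is analytic \cite[Theorem 6.2]{BS}.
\finishproof

\begin{Lemma}\label{Lem:A2}
Let $q,q'\ge0$, and let ${\mathcal X}$ be a smooth submanifold of
$H^q(M,\R^n)$ which is invariant under all $\tau_h$. Let
$\Phi:{\mathcal X}\to H^{q'}(M,\R^{n'})$ be smooth, with
$\Phi(f\circ\tau_h)=\Phi(f)\circ\tau_h$. Suppose that, at some
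$f\in{\mathcal X}$, $d_f\Phi$ has finite-dimensional kernel and closed range,
and that $\Phi(f)$ is smooth. Then:
\begin{itemize}
\item[(i)] $f$ is smooth;
\item[(ii)] if $f_k\to f$ in ${\mathcal X}$ and $\Phi(f_k)\to\Phi(f)$ in
$C^\infty$, then $f_k\to f$ in $C^\infty$;
\item[(iii)] if $q>d/2$ and ${\mathcal X}$, $\Phi$ and $\Phi(f)$ are real
analytic, then so is $f$.
\end{itemize}
\end{Lemma}

{\it Proof.} Choose finitely many real analytic maps $\phi_a:M\to\R^n$ such
that $\Lambda w=(\int w\cdot\phi_a)_a$ is injective on $\ker d_f\Phi$. Then
$(\Phi,\Lambda)$ is an immersion at $f$, so it has a smooth local left inverse
$L$. For $\tilde f$ near $f$ and small $h$,
\[
\tilde f\circ\tau_h
=L\big(\Phi(\tilde f)\circ\tau_h,\;\Lambda(\tilde f\circ\tau_h)\big).
\]
A change of variables moves $\tau_h$ onto the $\phi_a$. So
$\Lambda(\tilde f\circ\tau_h)$ is analytic in $h$, and its $h$-derivatives are
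continuous in $\tilde f\in L^2$. If $\Phi(\tilde f)$ is smooth, the right-hand
side is smooth in $h$, which gives (i). Differentiating at $h=0$ gives (ii).
In (iii), $L$ can be chosen analytic. Then $h\mapsto f(\tau_h(x))$ is analytic
for each $x$. Since $h\mapsto\tau_h(x)$ is an analytic submersion at $0$, $f$
is real analytic.
\finishproof

\end{document}
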